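# Personalized PageRank in Almost-Linear Local Time with an Adaptive Forward Stepwise Update

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute an $\varepsilon$-approximate personalized PageRank vector in time $\varepsilon^{-1-o(1)}$, independently of the size of the graph and of the teleportation probability $\alpha$. The classical push algorithm takes time $O(1/(\alpha\varepsilon))$, and the answer can have $\Omega(1/\varepsilon)$ nonzero entries, so our exponent is optimal. The method also solves $\ell_1$-regularized PageRank and $\ell_2$ flow diffusion. It gives local clustering in time almost linear in the cluster volume, whatever the conductance. The algorithm uses the update step of Adaptive Forward Stepwise regression: it selects an active set, refits by least squares, and moves halfway to the refit. A LASSO objective measures its progress.

## 1 Introduction

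Local graph algorithms explore a large network around one vertex without reading the rest of it. Personalized PageRank is their standard primitive. Its cost grows as the diffusion slows down, and slow diffusions are the ones needed to find well-separated clusters.

Let $G=(V,E)$ be a finite, connected, undirected, unweighted graph, accessed through degree and neighbor queries. Write $d$ for its degree vector, $D=\operatorname{diag}(d)$, $L$ for its Laplacian, and $\operatorname{vol}(S)=\sum_{v\in S}d_v$. Let $b$ be the indicator of a seed vertex $s$. For $\alpha\in(0,1/3]$, put $a=2\alpha/(1-\alpha)$ and $M=L+aD$. The PageRank vector of the lazy walk is $\pi_s=aDM^{-1}b$. Following Andersen, Chung and Lang (2006), we call $aDx$ an *$\varepsilon$-approximation* if

$$x\ge0,\qquad 0\le b-Mx\le\varepsilon d. \tag{1}$$

Vector inequalities are entrywise. Their push algorithm finds such an $x$, with support volume $O(1/\varepsilon)$, in time $O(1/(\alpha\varepsilon))$.

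Condition (1) is closely related to a nonnegative LASSO problem (Fountoulakis et al., 2019):

$$\min_{x\ge0}\ F_{\varepsilon,a}(x),\qquad F_{\varepsilon,a}(x)=\tfrac12x^\top(L+aD)x-\langle b,x\rangle+\varepsilon\langle d,x\rangle. \tag{2}$$

For $a>0$ this is $\ell_1$-regularized PageRank, up to scaling. For $a=0$ it is the dual of $\ell_2$ flow diffusion (Fountoulakis, Wang and Yang, 2020). Its solution has support volume at most $1/\varepsilon$. Chen, Peng and Wang (2021) solve such problems in nearly linear time, but they read the whole graph. The open problem we address is whether both properties can be had together: **can (1) and (2) be solved in time almost linear in $1/\varepsilon$, without the factor that depends on $\alpha$?**

Earlier work reduces this factor or trades it for another. Fountoulakis and Yang (2022) asked whether time $\tilde O(1/(\varepsilon\sqrt\alpha))$ is possible. Martínez-Rubio, Wirth and Pokutta (2023) obtained acceleration at the price of an extra factor of the support size. The strongest bounds we know are in two 2026 preprints, which we quote from memory and do not use. They are $\tilde O(1/\varepsilon^2)$ (Wei and Yang) and $\tilde O(1/(\varepsilon\sqrt\alpha))$ (Cui, Wei and Yang), and both come from repeated linear solves on a growing active set.

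The same obstacle appears in local clustering, introduced by Spielman and Teng (2013). For target conductance $\phi$, the evolving set algorithms of Andersen and Peres (2009) and Oveis Gharan and Trevisan (2012) spend about $\phi^{-1/2}$ work per unit of output volume.

We answer the question affirmatively. Our update step comes from Adaptive Forward Stepwise regression (AFS) of Zhang and Tibshirani (2024). AFS obtains LASSO-like fits from unpenalized least squares, by moving only a fraction $\rho$ of the way to the refit on a greedily selected active set. On a graph, each refit is a Laplacian solve. We give a selection rule under which these steps decrease a LASSO objective so quickly that $\varepsilon^{-o(1)}$ of them suffice.

### 1.1 Motivating example

Three examples with $a=0$ explain the design. They are not used in the proofs.

First, let $G$ be a long path with the seed at $0$. The solution of (2) is roughly $\varepsilon(k-|v|)_+^2$ with $k=1/(4\varepsilon)$. Its entries sum to $\Theta(\varepsilon^{-2})$, and a push adds at most one to this sum. A method that selects only vertices with nonzero residual gains two vertices per refit, so it needs $\Theta(1/\varepsilon)$ refits. Selection must look ahead.

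Second, on the same path, a full least squares fit on an interval leaves the whole residual on the two adjacent vertices. Forward Stepwise (FS) on growing intervals therefore never satisfies (1). Some residual must remain in the interior.

Third, attach $\varepsilon^{-1/3}$ long paths to the seed, and one more path of length $\varepsilon^{-1/3}$ leading to a huge binary tree. The solution extends to depth of order $\varepsilon^{-2/3}$ along the long paths, but breadth-first search spends its whole budget in the tree. The look-ahead must account for congestion on the way to a region.

### 1.2 Outline of the paper

Section 2 describes the algorithm and relates it to the LASSO and to online routing. Section 3 gives its guarantees. Section 4 applies them to PageRank, flow diffusion and clustering, and Section 5 discusses limitations. Proofs are in Appendix A. As in the work we cite, running times count arithmetic operations.

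## 2 Local Adaptive Forward Stepwise

### 2.1 The algorithm

The main algorithm works with $a=0$. We will see that its output locates the solution for every $a$ at once.

For a current fit $x$, the *residual* is $r=b-Lx$, and its entries sum to one. For a nonempty set $W\ne V$, let $L_W$ be the principal submatrix of $L$ on $W$. Vectors on $W$ are extended by zero. Refitting the coefficients in $W$ by least squares, with the others held fixed, gives

$$\nu=x+h,\qquad h=L_W^{-1}r_W.$$

The AFS update is $x\leftarrow(1-\rho)x+\rho\nu$. It multiplies the residual on $W$ by $1-\rho$ and moves the removed mass to the outer neighbors of $W$. The residual thus stays a probability vector. Unlike Zhang and Tibshirani, we select $W$ afresh at each step.

Let $\kappa(m)=m^{o(1)}$ be the function in Fact 1 below, and set

$$\beta=4\kappa(\varepsilon^{-2}),\qquad T=\lceil8\log_2(1/\varepsilon)\rceil+4,\qquad B=3456\,\beta^4T^2,\qquad K=\Big\lceil\sqrt{\log(1/\varepsilon)/\log B}\,\Big\rceil,$$

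$$\Lambda_k=\varepsilon B^{k-K},\qquad J=2B\varepsilon^{-3/K},\qquad \gamma_k=J^{-k}/\Lambda_0\qquad(0\le k\le K).$$

The quantities $B$, $B^K$ and $J$ are all $\varepsilon^{-o(1)}$. We assume that $\varepsilon$ is below a suitable absolute constant, since otherwise we may decrease it to that constant.

> **Algorithm 1: Local AFS**
>
> 1. Search from $s$, reading each degree before scanning its neighbors, until the volume seen exceeds $B/\Lambda_0$. If this never happens, return $V$.
> 2. Set $x=0$ and $\rho=1/2$.
> 3. For $k=1,\dots,K$, repeat the following.
>    - (a) If $r\le\Lambda_kd/2$, return $x$.
>    - (b) Let $W=\mathrm{Select}(r,\Lambda_k)$.
>    - (c) Compute the approximation $\tilde h$ to $L_W^{-1}r_W$ given in Lemma 3, and put $\nu=x+\tilde h$.
>    - (d) If $\langle r,\tilde h\rangle\le\gamma_k/(2B)$, go to the next $k$. Otherwise set $x\leftarrow(1-\rho)x+\rho\nu$.

### 2.2 Connection to the LASSO and Forward Stepwise

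Write $F_\lambda=F_{\lambda,0}$ and $Q=\langle r,h\rangle=h^\top Lh$. Suppose that the active set satisfies $\lambda\langle d,h\rangle\le Q/2$. Then

$$F_\lambda(x)-F_\lambda(x+\rho h)=\rho Q-\rho\lambda\langle d,h\rangle-\tfrac12\rho^2Q\ \ge\ \tfrac12\rho(1-\rho)Q.$$

A partial step toward the FS refit is therefore a descent step for the LASSO. This bound is largest at $\rho=1/2$, although other step sizes can be accommodated by changing $B$.

Coefficients only increase, so we measure the remaining progress by the one-sided gap

$$\Gamma_\lambda(x)=\sup_{y\ge0}\{F_\lambda(x)-F_\lambda(x+y)\}=\sup_{y\ge0}\{\langle r-\lambda d,y\rangle-\tfrac12y^\top Ly\}.$$

Our selection rule decreases the gap at penalty $\Lambda/B$ by an amount comparable to the gap at penalty $\Lambda$. Because the two penalties differ, this does not give geometric convergence at either one. Algorithm 1 therefore starts with a small penalty, closer to FS, and raises it $K$ times. Each increase divides the bound on the gap by $J$.

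### 2.3 Connection to online routing

To select $W$, we split the residual into particles and send each along a short route to a vertex with spare capacity. Edges become longer as they are used, and vertices are explored only when they fill up.

Load-dependent lengths come from online load balancing and multiplicative-weights flow algorithms (Awerbuch et al., 1995; Garg and Könemann, 2007). Their implementation through dynamic minimum-ratio cycles is due to van den Brand et al. (2024). We use the following deterministic data structure.

**Fact 1** (Chen, Kyng, Liu, Meierhans and Probst Gutenberg, 2024). *There are a nondecreasing function $1\le\kappa(m)=m^{o(1)}$ and a deterministic data structure with the following properties. It stores an oriented multigraph whose edges have lengths $\ell_e>0$, gradients $g_e$, and flow values $f_e$ that start at zero. Edges may be adaptively inserted, deleted or given new lengths. For fixed $q,\tau>0$, the operation* Apply *does one of two things.*

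- *It fails, certifying that $\langle g,\Delta\rangle\ge-q\sum_e\ell_e|\Delta_e|$ for every circulation $\Delta$.*
- *It adds to $f$ a circulation $\Delta$ with $\langle g,\Delta\rangle=-1$ and $\sum_e\ell_e|\Delta_e|\le\kappa(m)/q$. It reports some edges with their flow values, so that every edge has $\ell_e|f_e-\bar f_e|\le\tau$. Here $\bar f_e$ is the last reported value, or zero if there is none.*

*Any first $t$ successful calls make at most $t\kappa(m)/(q\tau)$ reports. If there are at most $m$ vertices, operations and reports, and all nonzero parameters have magnitude between $m^{-O(1)}$ and $m^{O(1)}$, the total time is $m^{1+o(1)}$.*

This is their fully dynamic minimum-ratio cycle structure, combined with the implicit flow maintenance of their "solver". The procedure below takes a nonnegative integer vector $p$ of particles, with total $|p|$, and a distance scale $R\ge1$.

> **Algorithm 2: Route$(p,R)$**
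>
> 1. Start a new data structure with one terminal $t$, $q=1/(4R)$ and $\tau=R$. Set $W=\emptyset$. When a vertex $v$ is first encountered, insert a *sink edge* $v\to t$ of length $R$ and gradient $0$.
> 2. For each $v$ in the support of $p$, insert a *return edge* $t\to v$ of length $R$ and gradient $-1$. Call Apply until it fails or has succeeded $p_v$ times. Then delete the return edge.
> 3. After each successful call, process the reports as follows.
>    - (a) For a reported edge $e$ of $G$, set $\ell_e\leftarrow\max\{\ell_e,|f_e|\}$.
>    - (b) If the sink edge of $w$ is reported with flow at least $d_w$, delete it and add $w$ to $W$. Insert the missing edges of $G$ at $w$, with length $\sqrt R$ and gradient $0$.
> 4. Return $W$ and the vector $p'$, where $p_v-p'_v$ is the number of successes at $v$.

Selection runs this procedure at all distance scales and keeps the scale that matters most.

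> **Algorithm 3: Select$(r,\Lambda)$**
>
> 1. Put $u=\Lambda/(6\beta T)$ and $H=\{v:r_v>\Lambda d_v/2\}$. Let $p^0_v=\lceil r_v/u\rceil$ on $H$, and zero elsewhere.
> 2. For $j=0,\dots,T-1$, compute $(W^j,p^{j+1})=\mathrm{Route}(p^j,2^j)$.
> 3. Let $j^*\in\{0,\dots,T-1\}$ maximize $2^j|p^j|$. Return $H$ if $j^*=0$, and $W^{j^*-1}$ otherwise.

**Theorem 1.** *Let $\Lambda_0\le\Lambda\le\varepsilon$ and $\operatorname{vol}(V)>B/\Lambda_0$. Suppose that $r=b-Lx\ge0$ and $H\ne\emptyset$. After scanning $r$, Select takes time $\varepsilon^{-1-o(1)}$ and returns a nonempty set $W$ with $\operatorname{vol}(W)\le B/\Lambda$. Moreover, $h=L_W^{-1}r_W$ and $Q=\langle r,h\rangle$ satisfy*

$$\text{(i) }\ \Gamma_\Lambda(x)\le BQ,\qquad\text{(ii) }\ \Lambda\langle d,h\rangle\le\tfrac12BQ,\qquad\text{(iii) }\ Q\ge\Lambda^2/B.$$

The routed flow bounds the gap from above, while the final edge lengths bound $Q$ from below. The proof is in Appendix A.2.

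## 3 Guarantees

### 3.1 Performance

**Theorem 2.** *Algorithm 1 is deterministic and runs in time $\varepsilon^{-1-o(1)}$. It returns either the whole vertex set, which then has volume at most $\varepsilon^{-1-o(1)}$, or a vector $x$ with*

$$x\ge0,\qquad0\le b-Lx\le\varepsilon d,\qquad\operatorname{vol}(\operatorname{supp}x)\le\varepsilon^{-1-o(1)}.$$

The $o(1)$ terms depend only on $\varepsilon$. The proof is in Appendix A.3.

### 3.2 Computation time

The algorithm performs at most $K(24BJ+1)=\varepsilon^{-o(1)}$ refits, compared with $\Theta(1/\varepsilon)$ in the first example.

The exponent one cannot be lowered. Consider a long path with $a\le\varepsilon^2$, and suppose that $x$ satisfies (1) and has $k$ nonzero entries. By (7) below, $x\le k$. The residual has at most $3k+1$ nonzero entries, so summing $b=(b-Mx)+Mx$ gives $1\le2\varepsilon(3k+1)+2ak^2$. Hence $k=\Omega(1/\varepsilon)$.

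## 4 PageRank and flow diffusion

The vector in Theorem 2 dominates the solution of (2) for every $a\ge0$. This is the least action principle familiar from sandpiles (Fey, Levine and Peres, 2010). One global solve on its support then finishes the computation.

**Theorem 3.** *The following hold with failure probability polynomially small in $\varepsilon$.*

*(a) For every $\alpha\in(0,1/3]$, a vector satisfying (1), with support volume at most $4/\varepsilon$, can be computed in time $\varepsilon^{-1-o(1)}$.*

*(b) Fix a constant $C$. Suppose that $\varepsilon^C\le a\le1$, or that $a=0$ and $\varepsilon\operatorname{vol}(V)>1$. Then (2) can be solved to additive error $\delta\in(0,1)$ in time $\varepsilon^{-1-o(1)}\log(2/\delta)$.*

For example, at $\alpha=\varepsilon^2$ every PageRank bound quoted in Section 1 is at least $\varepsilon^{-2}$, while ours is $\varepsilon^{-1-o(1)}$. For $\alpha>1/3$, push already takes time $O(1/\varepsilon)$.

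### 4.1 Extension to local clustering

Write $\partial S$ for the set of edges leaving $S$. Using Theorem 3 in the sweep procedure of Andersen, Chung and Lang removes the conductance from its running time.

**Theorem 4.** *Let $0<\phi\le1/20$ and $k\ge2$. Suppose that a nonempty set $C$ has $\operatorname{vol}(C)\le k$ and $|\partial C|\le\phi\operatorname{vol}(C)$. For seeds $s$ making up at least half the volume of $C$, an algorithm given $(s,\phi,k)$ finds, with high probability and in time $k^{1+o(1)}$, a nonempty set $S$ with*

$$\operatorname{vol}(S)\le40k,\qquad|\partial S|\le O\big(\sqrt{\phi\log k}\big)\operatorname{vol}(S).$$

## 5 Discussion

Personalized PageRank can be approximated in time almost linear in $1/\varepsilon$, however slowly the walk mixes. Shrunken least squares refits keep the residual a probability vector and decrease a LASSO objective. Congestion-aware selection makes the number of refits subpolynomial.

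The result is asymptotic, and we report no experiments. The subpolynomial factor is large. In particular, our bound improves on $\tilde O(1/(\varepsilon\sqrt\alpha))$ when $\alpha\le\varepsilon^{\Omega(1)}$, but not when $1/\alpha$ is polylogarithmic. We do not know whether the overhead can be made polylogarithmic, and we have not treated weighted or directed graphs.

## Appendix

## A Proof of results

### A.1 Preliminaries

Besides Fact 1, we use two published solvers.

**Fact 2** (Chuzhoy et al., 2020). *A Laplacian system with $m$ edges and polynomially bounded weights can be solved deterministically, to relative error $\delta$ in the energy norm, in time $m^{1+o(1)}\log(2/\delta)$.*

**Fact 3** (Chen, Peng and Wang, 2021). *Let $L'$ be the Laplacian of a connected graph with $m$ edges and polynomially bounded weights, and let $\sum_vc_v\ge0$. Put $\Phi(y)=\frac12y^\top L'y+\langle c,y\rangle$. In time $\tilde O(m\log(2/\delta))$ one can find, with high probability, a vector $y\ge0$ with $\Phi(y)\le(1-\delta)\min_{z\ge0}\Phi(z)$.*

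When necessary, we pad instances to size at least $1/\varepsilon$, so that quantities polynomial in $1/\varepsilon$ are polynomially bounded. Pendant vertices with $c_v=0$ do this without changing the optimum.

Orient the edges of $G$ arbitrarily. For a flow $f$, let $\operatorname{div}f$ be its net outflow at each vertex, and let $\|f\|$ be its Euclidean norm. Cauchy–Schwarz gives

$$|\langle\operatorname{div}f,y\rangle|\le\|f\|\sqrt{y^\top Ly}. \tag{3}$$

For nonempty $W\ne V$, the entries of $L_W^{-1}$ lie in $[0,|W|]$. Indeed, they are nonnegative and are bounded by the largest diagonal entry, which is an effective resistance to $V\setminus W$. Also,

$$r_W^\top L_W^{-1}r_W\ \ge\ \frac{\langle r,y\rangle^2}{y^\top Ly}\qquad\text{for every nonzero }y\text{ supported on }W. \tag{4}$$

**Lemma 1.** *The gap is nonnegative and has the following properties.*

1. *If $y\ge0$, then $\Gamma_\lambda(x+y)\le\Gamma_\lambda(x)-[F_\lambda(x)-F_\lambda(x+y)]$.*
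2. *If $r\le\lambda d+\operatorname{div}f$, then $\Gamma_\lambda(x)\le\|f\|^2/2$.*
3. *If $\operatorname{vol}(V)\ge1/\lambda$, then $\Gamma_\lambda(0)\le1/\lambda$.*

*Proof.* Nonnegativity follows by taking $y=0$ in the definition. Part 1 holds because $\{z:z\ge x+y\}\subseteq\{z:z\ge x\}$. Part 2 follows from (3).

For part 3, take a connected set $S\ni s$ with $\min\{|V|,\lceil1/\lambda\rceil\}$ vertices. It has volume at least $1/\lambda$. Route one unit from $s$ along a spanning tree of $S$, delivering $d_v/\operatorname{vol}(S)\le\lambda d_v$ to each $v\in S$. Fewer than $1/\lambda$ edges are used, and each carries at most one unit. Now apply part 2. ∎

### A.2 Proof of Theorem 1

We first analyze one distance scale.

**Lemma 2.** *Suppose that $\beta|p|\le B/\Lambda_0<\operatorname{vol}(V)$ and $1\le R\le2^T$. Then $\mathrm{Route}(p,R)$ takes time $\varepsilon^{-1-o(1)}$. Its output satisfies $\operatorname{vol}(W)\le\beta|p|$, and there are a flow $f$ and vectors $\sigma,y$ such that:*

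1. *$\operatorname{div}f=p-p'-\sigma$, where $\sigma\le3\beta d$ everywhere and $\sigma\ge d$ on $W$;*
2. *$\|f\|^2\le5\beta^2R|p|$;*
3. *$y\ge0$ is supported on $W$, equals $R$ on the support of $p'$, and has $y^\top Ly\le6\beta^2R|p|$.*

*If $p'\ne0$, then $R\le6\beta^3|p|^2$.*

*Proof.* Use Fact 1 with $m$ a sufficiently large constant multiple of $B/\Lambda_0$, so that $1/\varepsilon\le m\le\varepsilon^{-2}$. We check below that this budget suffices.

Only the current return edge has nonzero gradient. Each success therefore injects exactly one unit at the current source, and its circulation satisfies

$$\sum_e\ell_e|\Delta_e|\le\beta R. \tag{5}$$

There are at most $|p|$ successes.

*Sinks.* Let $f$ be the final flow on the edges of $G$. Let $\sigma_v$ be the flow on the sink edge of $v$ at its deletion or at termination, and zero if that edge was never inserted. It may be negative. Flow conservation gives $\operatorname{div}f=p-p'-\sigma$.

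Sink edges have length $R$. By (5), each success changes their flows by at most $\beta$ in total absolute value. By construction $\sigma\ge d$ on $W$, so

$$\operatorname{vol}(W)\le\sum_v|\sigma_v|\le\beta|p|.$$

While $v\notin W$, its last reported sink flow is below $d_v$, so its true sink flow is below $d_v+1$. One further success gives at most $d_v+1+\beta\le3\beta d_v$. This proves part 1.

*Energy.* For an inserted edge $e$ of $G$, let $m_e$ be the largest value of $|f_e|$ so far. Once the reports are processed, $\ell_e\ge\max\{\sqrt R,|\bar f_e|\}$, and hence

$$|f_e|\le|\bar f_e|+R/\ell_e\le2\ell_e.$$

Lengths never decrease, so $m_e\le2\ell_e$ before each call. By (5), $|\Delta_e|\le\beta R/\ell_e\le\beta\ell_e$. One success thus increases $\sum_em_e^2$ by at most

$$\sum_e|\Delta_e|(2m_e+|\Delta_e|)\le(4+\beta)\sum_e\ell_e|\Delta_e|\le5\beta^2R.$$

At termination $\sum_em_e^2\le5\beta^2R|p|$, which proves part 2. The inserted edges of $G$ are exactly those meeting $W$, and $\ell_e^2\le R+m_e^2$. Consequently,

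$$\sum_{e\text{ meeting }W}\ell_e^2\le R\operatorname{vol}(W)+5\beta^2R|p|\le6\beta^2R|p|. \tag{6}$$

*Distances.* Since $W\ne V$, we can define $y_v=\min\{R,\operatorname{dist}_\ell(v,V\setminus W)\}$ using the final lengths. This vector is supported on $W$ and changes by at most $\ell_e$ across each edge meeting $W$. So (6) bounds $y^\top Ly$.

If $p'_v>0$, then Apply failed at $v$. At that time there was no path of length at most $R$ from $v$ to a vertex outside the current $W$. Such a path, together with its sink edge and the return edge, would form a cycle with gradient $-1$ and length at most $3R$, contradicting the certificate. Afterwards $W$ only grows and lengths only increase. Hence $y_v=R$, which proves part 3.

Some path from this $v$ to $V\setminus W$ has at most $|W|$ edges. Cauchy–Schwarz along it gives $R^2\le|W|\,y^\top Ly\le6\beta^3R|p|^2$, which is the last assertion.

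*Time.* There are at most $2|p|$ calls and $\beta|p|$ reports. We scan neighbors only at vertices of $W$. The total number of vertices and operations is therefore $O(\beta|p|)$, and (6) bounds all lengths polynomially. These estimates hold at every intermediate time, so the budget $m$ is never exceeded. Fact 1 gives the running time. ∎

*Proof of Theorem 1.* On $H$ we have $r_v>\Lambda/2\ge u$, so $r_v\le up^0_v\le2r_v$. Since $r$ sums to one,

$$\beta|p^0|\le2\beta/u=12\beta^2T/\Lambda\le B/\Lambda.$$

Lemma 2 therefore applies at every scale. Also $p^0\ge d$ on $H$, so $\operatorname{vol}(H)\le|p^0|$. This proves the claims about time and volume.

For small $\varepsilon$, we have $\beta\le1/\varepsilon$ and $|p^0|\le\varepsilon^{-2}$. Thus $2^{T-1}>6\beta^3|p^0|^2$, and Lemma 2 gives $p^T=0$. Put

$$\mu=2^{j^*}|p^{j^*}|\ge1.$$

*Upper bound on the gap.* Let $f^j,\sigma^j$ be given by Lemma 2 at scale $2^j$, and put $f^{\rm tot}=\sum_jf^j$. Then

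$$p^0=\operatorname{div}f^{\rm tot}+\sum_j\sigma^j\le\operatorname{div}f^{\rm tot}+3\beta Td,\qquad\|f^{\rm tot}\|^2\le5\beta^2T^2\mu.$$

It follows that $r\le\Lambda d/2+up^0\le\Lambda d+\operatorname{div}(uf^{\rm tot})$. Lemma 1 yields

$$\Gamma_\Lambda(x)\le\tfrac52u^2\beta^2T^2\mu\le\Lambda^2\mu.$$

*Lower bound on $Q$.* If $j^*=0$, take $y=\mathbf 1_H$ in (4). Then $\langle r,y\rangle\ge u\mu/2$ and $y^\top Ly\le\operatorname{vol}(H)\le\mu$.

If $j^*\ge1$, consider the call with $R=2^{j^*-1}$, $p=p^{j^*-1}$ and $p'=p^{j^*}$. By the choice of $j^*$, we have $R|p|\le\mu$ and $R|p'|=\mu/2$. The vector $y$ of Lemma 2 is supported on $W$, which is therefore nonempty, and it satisfies

$$\langle r,y\rangle\ge\tfrac u2R|p'|=\tfrac{u\mu}4,\qquad y^\top Ly\le6\beta^2\mu.$$

In both cases (4) gives

$$Q\ge\frac{u^2\mu}{96\beta^2}=\frac{\Lambda^2\mu}B.$$

This proves (i) and (iii).

*Size of the penalty.* We have $h\ge0$ and $h^\top Lh=Q$. If $j^*=0$, then $\Lambda d\le2r$ on $W$, so $\Lambda\langle d,h\rangle\le2Q$.

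Otherwise, use $f$ and $\sigma$ from the same call as above. Since $h$ is supported on $W$, Lemma 2 and (3) give

$$\langle d,h\rangle\le\langle\sigma,h\rangle=\langle p-p',h\rangle-\langle\operatorname{div}f,h\rangle\le\frac{2Q}u+\sqrt{5\beta^2\mu Q}\le\frac{24\beta^2Q}u.$$

The last step uses $\mu\le96\beta^2Q/u^2$. Therefore $\Lambda\langle d,h\rangle\le144\beta^3TQ\le BQ/2$, which proves (ii). ∎

### A.3 Proof of Theorem 2

The next lemma allows approximate linear solves.

**Lemma 3.** *In the setting of Theorem 1, one can compute in time $\varepsilon^{-1-o(1)}$ a vector $\tilde h$ with*

$$0\le\tilde h\le h,\qquad L\tilde h\le r,\qquad0.9\,Q\le\langle r,\tilde h\rangle\le Q.$$

*The update $x'=x+\tilde h/2$ has nonnegative residual, and*

$$F_{\Lambda/B}(x)-F_{\Lambda/B}(x')\ge Q/12.$$

*Proof.* Put $\eta=\Lambda^2/(20B|W|^2)$. Contract $V\setminus W$ to one vertex, and use Fact 2 to find $z$ with

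$$\|L_Wz-(r_W-\eta\mathbf 1)\|_\infty\le\eta.$$

The required relative accuracy is polynomial in $\varepsilon$, because $L_W$ has polynomially bounded condition number. Then $0\le r_W-L_Wz\le2\eta\mathbf 1$, so

$$0\le h-z\le2\eta|W|^2\mathbf 1\le\tfrac Q{10}\mathbf 1,$$

by Theorem 1(iii). Let $\tilde h=z_+$. Since $h\ge0$ and $r$ sums to one, the bounds on $\tilde h$ and $\langle r,\tilde h\rangle$ follow.

Where $\tilde h_v>0$, we have $(L\tilde h)_v\le(L_Wz)_v\le r_v$. Elsewhere $(L\tilde h)_v\le0\le r_v$. Hence $L\tilde h\le r$, and the new residual is at least $r/2$.

This also gives $\tilde h^\top L\tilde h\le\langle r,\tilde h\rangle$. By Theorem 1(ii), the decrease in $F_{\Lambda/B}$ is at least

$$\tfrac12\langle r,\tilde h\rangle-\tfrac14Q-\tfrac18\langle r,\tilde h\rangle\ge\big(\tfrac38\cdot0.9-\tfrac14\big)Q\ge\tfrac Q{12}.\qquad∎$$

*Proof of Theorem 2.* Assume that step 1 does not return. By Lemma 3, $x\ge0$ and $r\ge0$ throughout. We show by induction that level $k$ starts with

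$$\Gamma_{\Lambda_{k-1}}(x)\le\gamma_{k-1}.$$

For $k=1$, this is Lemma 1(3).

Each update at level $k$ has $Q>\gamma_k/(2B)$. By Lemmas 3 and 1(1), it lowers $\Gamma_{\Lambda_{k-1}}$ by at least $\gamma_k/(24B)$. The gap is nonnegative, so the level has at most $24B\gamma_{k-1}/\gamma_k=24BJ$ updates.

If the level ends in step 3(d), then $Q\le\gamma_k/B$. Theorem 1(i) gives $\Gamma_{\Lambda_k}(x)\le\gamma_k$, which completes the induction.

At the last level, $\gamma_K=2^{-K}\varepsilon^2<\varepsilon^2$. By Theorem 1(iii), that level cannot end in step 3(d). The algorithm therefore returns in step 3(a), and at that point $r\le\varepsilon d$.

There are at most $K(24BJ+1)=\varepsilon^{-o(1)}$ rounds, each with an active set of volume at most $B/\Lambda_0$. So the support of $x$ has volume at most $\varepsilon^{-1-o(1)}$, and $r$ has at most $\varepsilon^{-1-o(1)}$ nonzero entries. Scanning $r$, selecting and refitting take time $\varepsilon^{-1-o(1)}$ per round. ∎

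### A.4 Proof of Theorem 3

*Part (b).* Write $M=L+aD$, allowing $a=0$. The assumptions make the objective coercive on the nonnegative orthant, so it has a minimizer $y^*$.

Its residual $r^*=b-My^*$ is at most $\varepsilon d$, with equality on $\operatorname{supp}y^*$. Off the support, $r^*\ge0$ because the off-diagonal entries of $M$ are nonpositive. The entries of $r^*$ sum to at most one, so $\operatorname{vol}(\operatorname{supp}y^*)\le1/\varepsilon$.

Run Algorithm 1. If it returns $V$, put $U=V$. Otherwise put $U=\operatorname{supp}x$; we claim that $y^*\le x$.

Let $z=(y^*-x)_+$. We have $Mx\ge Lx\ge b-\varepsilon d$, while $My^*=b-\varepsilon d$ on $\operatorname{supp}z$. Therefore

$$z^\top Mz\le z^\top M(y^*-x)\le0.$$

If $a>0$, this forces $z=0$. If $a=0$, it forces $z$ to be constant. In that case $y^*$ vanishes somewhere, because $\varepsilon\operatorname{vol}(V)>1$, so again $z=0$. In all cases $\operatorname{supp}y^*\subseteq U$.

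It remains to solve the problem restricted to $U$. If $U=V$ and $a=0$, Fact 3 applies directly with $c=\varepsilon d-b$. Otherwise, contract $V\setminus U$ to a ground vertex $o$, creating it if $U=V$. For $a>0$, add an edge of weight $ad_v$ from each $v\in U$ to $o$. Set $c_v=\varepsilon d_v-b_v$ on $U$ and $c_o=1$.

On vectors with $y_o=0$, the function $\Phi$ equals $F_{\varepsilon,a}$. Replacing any $y\ge0$ by $(y-y_o\mathbf 1)_+$ does not increase the quadratic term. It changes the linear term by

$$-y_o-\sum_{v\in U}c_v\min\{y_v,y_o\}\le0,$$

since the negative entries of $c$ have total magnitude at most one. So Fact 3 solves the restricted problem.

The optimum has magnitude at most $1/(2a)$ if $a>0$, and at most $1/\varepsilon$ if $a=0$, by Lemma 1. Relative accuracy $\delta\varepsilon^{O(1)}$ therefore suffices.

*Part (a).* Put $a_0=\varepsilon^2/8$, and suppose first that $a\ge a_0$. Apply part (b) with penalty $\varepsilon/4$, and let $y^*$ be the minimizer for that penalty. An objective error $\delta$ implies $\|y-y^*\|_\infty^2\le2\delta/a$. We can therefore obtain $\|y-y^*\|_\infty\le\eta$, where $\eta=\varepsilon/24$.

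Set $y'=(y-\eta\mathbf 1)_+$. Then $y^*-2\eta\mathbf 1\le y'\le y^*$. So $y'$ has support volume at most $4/\varepsilon$, and

$$|M(y'-y^*)|\le6\eta d=\varepsilon d/4.$$

The residual $r'=b-My'$ is thus at most $\varepsilon d/2$. It is nonnegative on $\operatorname{supp}y'$, where $r^*=\varepsilon d/4$, and it is automatically nonnegative elsewhere. This proves (1).

Now suppose that $a<a_0$, and compute $y'$ and $r'$ for $a_0$. We use the following observation:

$$z\ge0,\ \ Lz\le b\quad\Longrightarrow\quad\max z-\min z\le|\operatorname{supp}z|. \tag{7}$$

To prove it, sum $Lz\le b$ over a superlevel set of $z$. The differences across the edges leaving that set are positive and sum to at most one. So $z$ changes by at most one across every edge. A path of at most $|\operatorname{supp}z|$ edges joins a maximizer to a minimizer, which gives (7).

Let $\theta=\min y'$, which is zero unless $y'$ is positive on all of $V$. Put $x=y'+(a_0/a-1)\theta\mathbf 1$. This vector has the same support as $y'$, and

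$$b-(L+aD)x=r'+(a_0-a)D(y'-\theta\mathbf 1).$$

By (7), the last term lies between $0$ and $a_0(4/\varepsilon)d=\varepsilon d/2$. Hence $x$ satisfies (1). ∎

### A.5 Proof of Theorem 4

The argument is the standard analysis of PageRank sweeps, included for completeness. Apply Theorem 3(a) with $a=20\phi$ and $\varepsilon=1/(10k)$. Return the nonempty set $S=\{x>t\}$, $t\ge0$, with the smallest ratio $|\partial S|/\operatorname{vol}(S)$. Sorting and sweeping take time $\tilde O(k)$, and $\operatorname{vol}(S)\le40k$.

Let $z=M^{-1}D\mathbf 1_C/\operatorname{vol}(C)$. Since $M^{-1}\ge0$ entrywise and $M\mathbf 1=ad$, we have $0\le z\le1/(a\operatorname{vol}(C))$. Summing $Mz$ over $V\setminus C$ gives

$$a\sum_{v\notin C}d_vz_v\le\frac{|\partial C|}{a\operatorname{vol}(C)}\le\frac1{20}.$$

The left side is the degree-weighted average of $\pi_s(V\setminus C)$ over $s\in C$. By Markov's inequality, $\pi_s(C)\ge0.9$ for seeds making up at least half the volume of $C$. Fix such a seed.

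Condition (1) gives $\pi_s-\varepsilon d\le aDx\le\pi_s$. Hence $a\sum_{v\in C}d_vx_v\ge0.8$, and $ax_v\le1$ for all $v$. Vertices of $C$ with $ax_v<0.4/k$ contribute at most $0.4$ to this sum. The other values fall into $O(\log k)$ dyadic classes, so for some $\theta>0$,

$$a\theta\operatorname{vol}\{x\ge2\theta\}=\Omega(1/\log k).$$

Put $y=\min\{(x-\theta)_+,\theta\}$, a nondecreasing 1-Lipschitz function of $x$. Since $Lx\le b$,

$$y^\top Ly\le y^\top Lx\le\theta,\qquad y^\top Dy\ge\theta^2\operatorname{vol}\{x\ge2\theta\}.$$

Thus $y^\top Ly/y^\top Dy=O(\phi\log k)$. By the sweep form of Cheeger's inequality, some nonempty set $\{y>t\}$ with $t\ge0$ has ratio at most $\sqrt{2\,y^\top Ly/y^\top Dy}$. That set is also a superlevel set of $x$, so the returned set does at least as well. ∎
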